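# Almost every solution of the spatial five-body problem is global

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in the Newtonian five-body problem in $\mathbb R^3$, with arbitrary positive masses, almost every initial condition has a solution defined for all time. This settles the five-body case of the first problem on Simon's 1984 list. The answer was previously known only for at most four bodies (Saari, 1977). We also prove that, for any number of bodies, the set of noncollision singularities contains no open set.

## 1. Introduction

Consider Newton's equations
$$\ddot q_i=\sum_{j\ne i}m_j\frac{q_j-q_i}{|q_j-q_i|^3},\qquad q_i\in\mathbb R^d,\quad m_i>0,\quad i=1,\dots,N .$$
Let $[0,T)$ be the maximal forward interval of existence. A solution is *singular* if $T<\infty$. The singularity is a *collision* if all positions converge as $t\to T$, and a *noncollision singularity* otherwise. By von Zeipel's theorem [M], the positions are unbounded in the second case.

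Noncollision singularities exist. Xia [Xi] constructed them for five bodies in space, Gerver [G] for many bodies in the plane, and Xue [Xu] for four bodies in the plane; see also [GHX]. The main remaining question is whether singular initial conditions have measure zero. This is the first problem in Simon's list [Si] and Conjecture 1 in [Xu].

The best previous results are the following.

- Collisions have measure zero for every $N$ (Saari [S1]; see also Fleischer and Knauf [FK1]).
- Noncollision singularities have measure zero for $N=4$ (Saari [S2]; see also Knauf [K]).
- Quaschner [Q] proved measure zero for singular solutions that split into separate subsystems, provided the unbounded subsystems have four bodies each and distinct asymptotic directions.

As [Q] records in September 2026, the problem was open for every $N\ge5$.

**Theorem A.** *Let $d\ge3$ and let the masses be arbitrary.*

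1. *For $N=5$, the singular initial conditions have Lebesgue measure zero.*
2. *More generally, let $N\ge5$. Consider the singular solutions for which there is a set $S$ of five bodies such that every distance $|q_i-q_j|$ with $i\ne j$ and $\{i,j\}\not\subset S$ stays bounded away from zero on $[0,T)$. Their initial conditions have measure zero.*

By time reversal, almost every five-body solution is therefore defined on all of $\mathbb R$.

The second theorem places no restriction on the number of bodies involved. Displacement energy is recalled in Section 6.

**Theorem B.** *Let $N$, $d$ and the masses be arbitrary. Let $\mathcal K$ be a compact set of initial conditions, all leading to noncollision singularities by a fixed time. Then $\mathcal K$ has displacement energy zero. Consequently, the set of initial conditions leading to noncollision singularities has empty interior.*

We do not settle Simon's problem for $N\ge6$, nor for five bodies in the plane. Theorem B does not assert that global solutions are dense, since it does not exclude a locally dense set of collision orbits.

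**Method.** As in [S1, S2, FK2], we use Liouville's theorem and show that singular orbits must pass through very small sets. The new ingredient is to stop the orbit when the *second smallest* mutual distance first equals $v^{-2}$. We prove that until then all speeds are $O(v)$, apart from the internal speed of the closest pair, and that the system has size $o(v)$. The proof is an analogue in velocity space of von Zeipel's cluster argument.

A volume count then bounds the measure of the singular set by $O(v^{7-2d})$, which suffices for $d\ge4$. For $d=3$ we gain the missing power of $v$ by following the orbit backwards to its previous encounter. No classification of singular motions is needed.

## 2. Setting

It suffices to prove part 2 of Theorem A with $S=\{1,\dots,5\}$. For part 1 the reader may ignore the outside bodies and put $f_i=0$ below.

In Sections 2–5, $q_1,\dots,q_5$ denote positions relative to the centre of mass of $S$. The state $z=(q_i,\dot q_i)_{i\le5}$ lies in a vector space $\Gamma$ of dimension $8d$. Put
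$$K=\tfrac12\sum m_i|\dot q_i|^2,\quad U=\sum_{i<j}\frac{m_im_j}{|q_i-q_j|},\quad H=K-U,\quad L=\sum m_i\,q_i\wedge\dot q_i ,$$
with sums over $S$.

For a solution as in part 2, the outside bodies and the centre of mass of $S$ have bounded accelerations, hence bounded positions and velocities. Conservation of total energy and angular momentum then shows that $H$ and $L$ are bounded.

So it is enough to show, for each integer $M\ge1$, that the following Borel set $A_M$ is null. It consists of the initial conditions with $T\le M$ such that, on $[0,T)$:

- all distances involving an outside body are at least $1/M$;
- the positions and velocities of the outside bodies and of the centre of mass of $S$ have norm at most $M$;
- $|H|\le M$ and $|L|\le M$.

**Constants.** In Sections 2–5, the constants $C,c>0$ and those in $O(\cdot)$ depend only on $d$, the masses and $M$. The threshold in "for large $v$" may depend on the solution and on a parameter $\kappa$ introduced later.

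For solutions starting in $A_M$,
$$\ddot q_i=\sum_{j\in S\setminus\{i\}}m_j\frac{q_j-q_i}{|q_j-q_i|^3}+f_i,\qquad |f_i|\le C,\quad |f_i-f_j|\le C|q_i-q_j| .$$
The last bound holds because $x/|x|^3$ is Lipschitz on $\{|x|\ge1/M\}$.

**Lemma 1.** *Let $E\subset\Gamma$ be a Borel set of volume $|E|$, and let $\tau>0$. The initial conditions in $A_M$ for which $z(t)$ spends total time at least $\tau$ in $E$ have measure at most $C|E|/\tau$.*

*Proof.* The time-$t$ map is injective and preserves volume. Along solutions from $A_M$, the phase coordinates other than $z$ stay in a fixed bounded set. So the initial conditions in $A_M$ with $T>t$ and $z(t)\in E$ have measure at most $C|E|$. Integrate over $t\in[0,M]$ and apply Markov's inequality. ∎

Let $r\le s$ be the smallest and second smallest of the ten mutual distances in $S$, counted with multiplicity. Let $R=\max|q_i|$.

At each state choose a closest pair, breaking ties by a fixed rule, and replace it by its centre of mass. This leaves four point masses, which we call **particles**, as opposed to the five **bodies**. Let $w$ be the largest speed of a particle. The energy bound gives
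$$c\,w^2\le K\le M+C/r. \tag{1}$$

## 3. A priori bounds

The bound in the next lemma is independent of both the initial velocities and the length of the time interval.

**Lemma 2.** *Let points $a_1,\dots,a_n\in\mathbb R^d$ with masses $\mu_i>0$ satisfy, on a compact interval $I$,*
$$\mu_i\ddot a_i=\sum_{j\ne i}F_{ij}+G_i,$$
*where the forces are continuous and*
$$F_{ij}=-F_{ji},\qquad |F_{ij}|\le\frac{b_0}{\sigma^2+|a_i-a_j|^2},\qquad \sum_i\int_I|G_i|\,dt\le g\,\sigma^{-1/2}.$$
*Then $|\dot a_i(t)-\dot a_i(t')|\le D\sigma^{-1/2}$ for all $t,t'\in I$, where $D$ depends only on $n,d,b_0,g$ and the masses.*

*Proof.* Rescaling lengths by $\sigma$ and times by $\sigma^{3/2}$, we may assume $\sigma=1$. We use induction on $n$, for all $g$ at once. The case $n=1$ is clear.

Let $D'$ be a constant that works for every proper subset of the points, with $g+1$ in place of $g$. Put $b=\pi n^2b_0$ and $\gamma=b+2D'+1$. Fix a coordinate axis, and let $u_i$ be the corresponding component of $\dot a_i$.

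Call $t$ a *splitting time* if the indices can be divided into two nonempty sets $P,P'$ with $u_i(t)-u_j(t)\ge\gamma$ for all $i\in P$, $j\in P'$.

Before the first splitting time, or throughout $I$ if there is none, the numbers $u_i$ span an interval of length at most $n\gamma$. Their mass-weighted mean varies by at most $g/\sum\mu_i$. So each $u_i$ varies by at most $2n\gamma+g/\sum\mu_i$ during this period.

Starting at the first splitting time, take the maximal interval on which $u_i-u_j\ge b$ for all $i\in P$, $j\in P'$. There the chosen coordinate of $a_i-a_j$ increases at rate at least $b$, so
$$\int|F_{ij}|\,dt\le\frac{b_0}{b}\int_{\mathbb R}\frac{d\xi}{1+\xi^2}=\frac1{n^2}.$$
Thus $P$ and $P'$ each satisfy the hypotheses with $g+1$ on this interval, and each velocity varies there by at most $D'$. It follows that $u_i-u_j\ge\gamma-2D'>b$. The interval therefore extends to the end of $I$.

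This bounds the change of each $u_i$ on all of $I$. Repeat for each axis. ∎

From now until the end of Section 5, all solutions start in $A_M$.

**Lemma 3.** *Let $0<\sigma\le1$, and suppose $s\ge\sigma$ on a compact interval $I\subset[0,T)$. Then at least one of the following holds.*

*(a) $w\le C\sigma^{-1/2}$ on $I$.*

*(b) One fixed pair is the closest pair throughout $I$, its distance is at most $\sigma/4$, and each particle's velocity varies by at most $C\sigma^{-1/2}$ on $I$.*

*Moreover, if $w\le V$ on $I$ with $V\ge\sigma^{-1/2}$, then*
$$|q_i(t)-q_i(t')|\le CV|t-t'|+\sigma\qquad(t,t'\in I). \tag{2}$$

*Proof.* By (1) there is a constant $C_0$ such that $w>C_0\sigma^{-1/2}$ implies $r<\sigma/4$. Where $r<\sigma$, the closest pair is unique and locally constant, and $w$ is continuous. Hence the set $\{t\in I: w>C_0\sigma^{-1/2}\}$ is relatively open.

Let $I'$ be one of its components. On the closure of $I'$ the closest pair is fixed and $r\le\sigma/4$. The distance between bodies in different particles is at least $\sigma$, and differs from the distance between those particles by at most $\sigma/4$. So Lemma 2 applies to the four particles, with the $f_i$ providing the external forces. Their velocities vary by at most $C\sigma^{-1/2}$ on the closure of $I'$.

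If $I'=I$, this is (b). Otherwise $I'$ has an endpoint at which $w\le C_0\sigma^{-1/2}$, so $w\le C\sigma^{-1/2}$ on $I'$. If no component equals $I$, we obtain (a).

For (2), take a smooth function $0\le\chi\le1$ that equals $1$ on $[0,\frac14]$ and $0$ on $[\frac12,\infty)$. Put
$$\tilde q_i=q_i-\sum_{j\ne i}\frac{m_j}{m_i+m_j}\,\chi\!\left(\frac{|q_i-q_j|}{\sigma}\right)(q_i-q_j).$$
At most one term of the sum is nonzero, so $|\tilde q_i-q_i|\le\sigma/2$. Where $r<\sigma/4$, the point $\tilde q_i$ is a particle and has speed at most $V$. Elsewhere its speed is at most $C\sigma^{-1/2}$, by (1). Integrating gives (2). ∎

**Lemma 4.** *For $0\le t'\le t<T$,*
$$R(t)\le C\bigl(1+R(t')+(t-t')\,w(t)\bigr).$$

*Proof.* Let $Y=\sum m_i|q_i|^2$ and $R_*=\max_{[t',t]}R$. On $[t',t]$ the Lagrange–Jacobi identity gives
$$\ddot Y=2K+2H+2\sum m_i\,q_i\cdot f_i\ge-C(1+R_*).$$
Split $\dot Y(t)$ into the contribution of the four particles and the internal contribution of the closest pair. By (1), the latter is at most $Cr\sqrt{1+1/r}\le C(1+R_*)$. So
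$$\dot Y(t)\le CR_*w(t)+C(1+R_*).$$
By the lower bound on $\ddot Y$, the same upper bound, with a larger $C$, holds for $\dot Y$ on all of $[t',t]$. Integrating,
$$cR_*^2\le\max_{[t',t]}Y\le CR(t')^2+CR_*(t-t')w(t)+C(1+R_*).$$
This implies the claim. ∎

## 4. Volume estimates

A **frame** is a system of Jacobi coordinates obtained by successive mergers. Let $x_1$ be the difference of two bodies, and replace these by their centre of mass. Let $x_2$ be the difference of two of the four resulting points, and merge these too. The bodies are now divided into three **blocks**. Let $y_1$ be the difference of the centres of two blocks. Merge these, and let $y_2$ be the difference of the last two points.

There are finitely many frames. Each gives linear coordinates on $\Gamma$, in which $K$ is a positive linear combination of $|\dot x_1|^2,|\dot x_2|^2,|\dot y_1|^2,|\dot y_2|^2$ and
$$L=\mu_1\,x_1\wedge\dot x_1+\mu_2\,x_2\wedge\dot x_2+\nu_1\,y_1\wedge\dot y_1+\nu_2\,y_2\wedge\dot y_2 ,$$
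with positive reduced masses $\mu_k,\nu_k$.

A state is **admissible** in a frame if $|H|,|L|\le M$, the vector $x_1$ joins the chosen closest pair, and $|x_1|\le1$. For such a state,
$$|x_1\wedge\dot x_1|\le C|x_1|^{1/2},\qquad |\dot x_2|,|\dot y_1|,|\dot y_2|\le2w,\qquad |y_1|,|y_2|\le 2R. \tag{3}$$

We use three elementary estimates.

**(V1)** *Fix all coordinates except $(x_1,\dot x_1)$. The values of $(x_1,\dot x_1)$ giving an admissible state with $|x_1|\le\varepsilon$ have volume at most $C\varepsilon^{(d+2)/2}$.*

Indeed, for fixed $x_1$, the condition $|H|\le M$ confines $|\dot x_1|^2$ to an interval of bounded length. Also $|\dot x_1|^2\le C/|x_1|$. So the allowed velocities have volume at most $C|x_1|^{-(d-2)/2}$. Now integrate over $x_1$.

**(V2)** *For any bivector $\Lambda$, the set*
$$\{(y,\dot y):\ |y|\le X,\ |\dot y|\le V,\ |y\wedge\dot y-\Lambda|\le C\}$$
*has volume at most $CXV(1+|\Lambda|)^{2-d}$.*

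To see this, write $y=\xi\omega$ and $\dot y=\dot\xi\,\omega+\eta/\xi$, with $\xi>0$, $|\omega|=1$ and $\eta\perp\omega$. Then
$$dy\,d\dot y=d\xi\,d\dot\xi\,d\omega\,d\eta,\qquad y\wedge\dot y=\omega\wedge\eta. \tag{4}$$
The variables $\xi,\dot\xi$ contribute at most $2XV$. For fixed $\omega$, the vector $\eta$ lies in a set of bounded diameter. This proves the claim for bounded $|\Lambda|$.

If $|\Lambda|$ is large and $(\omega_0,\eta_0)$ is one allowed value, then $|\eta_0|\ge|\Lambda|/2$, and every allowed $\omega$ satisfies $|\omega\wedge\omega_0\wedge\eta_0|\le C$. So $\omega$ lies within $C/|\Lambda|$ of a fixed great circle. This gives the factor $|\Lambda|^{2-d}$.

**(V3)** *The set of $(y_1,\dot y_1,y_2,\dot y_2)$ with $|y_k|\le X$, $|\dot y_k|\le V$, $|y_1\wedge\dot y_1|\le\Delta$ and*
$$|\nu_1\,y_1\wedge\dot y_1+\nu_2\,y_2\wedge\dot y_2|\le C \tag{5}$$
*has volume at most $C(XV)^2\Delta$.*

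This follows by applying (V2) to $(y_2,\dot y_2)$ and (4) to $(y_1,\dot y_1)$, since
$$\int_{\eta\in\mathbb R^{d-1},\ |\eta|\le\Delta}(1+|\eta|)^{2-d}\,d\eta\le C\Delta .$$

### The small sets

Let $B$ be the constant supplied by Proposition 6 below. It depends only on $d$, the masses and $M$. Let $0<\kappa<1$, let $v$ be large, and put
$$\rho=v^{-2/5},\qquad\lambda=\rho^{-1/2}=v^{1/5}.$$

Let $E_v$ be the set of states that, in some frame, are admissible and satisfy
$$|x_1|,|x_2|\le Bv^{-2},\qquad|\dot x_2|,|\dot y_1|,|\dot y_2|\le Bv,\qquad|y_1|,|y_2|\le\kappa v .$$
Define $E_v^*$ in the same way, with the additional condition $|y_1\wedge\dot y_1|\le Bv$.

For $d=3$ we need two more families. Let $W$ be a power of $2$ in $[v^{1/2},Bv]$, and put $\beta=\rho^2+W^{-1}$. Consider states that, in some frame, are admissible and satisfy
$$\begin{gathered}|x_1|\le BW^{-2},\qquad|x_2|\le2\rho,\qquad|x_2\wedge\dot x_2|\le B\beta,\\ |\dot x_2|,\ |y_1|,\ |y_2|,\ |\dot y_1|,\ |\dot y_2|\le BW.\end{gathered} \tag{6}$$
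Define $F_{v,W}$ by the additional condition $|\dot x_2|\le B\lambda$. Define $G_{v,W}$ instead by the additional condition
$$|y_1\wedge(\dot y_1+\theta\dot x_2)|\le B\lambda W\quad\text{for some }\theta\in\Theta. \tag{7}$$
Here $\Theta$ is the finite set of numbers $\pm m/m'$, where $m,m'$ are total masses of nonempty subsets of $S$. In particular $0\notin\Theta$.

**Lemma 5.** *We have $|E_v|\le Cv^{4-2d}$. For $d=3$,*
$$|E_v^*|\le C\kappa^2v^{-3},\qquad|F_{v,W}|\le C\rho\beta^2\lambda W,\qquad|G_{v,W}|\le C\rho\beta^2\lambda^2\log^2W .$$
*The constants do not depend on $\kappa$.*

*Proof.* Fix a frame. On all these sets $x_1\wedge\dot x_1$ and $x_2\wedge\dot x_2$ are bounded, so (5) holds. We always integrate over $(x_1,\dot x_1)$ first, using (V1).

*The sets $E_v$ and $E_v^*$.* The variables $(x_1,\dot x_1)$ contribute $Cv^{-d-2}$, and $(x_2,\dot x_2)$ contribute $Cv^{-d}$. By (V3), the remaining variables contribute $C\kappa^2v^4\Delta$. Take $\Delta=Bv^2$ for $E_v$ and $\Delta=Bv$ for $E_v^*$.

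*The set $F_{v,W}$.* Now $d=3$. Under (6), the variables $(x_1,\dot x_1)$ contribute $CW^{-5}$. For fixed $u=\dot x_2$, the vector $x_2$ lies in a cylinder of length $4\rho$ and radius $B\beta/|u|$. So it contributes $C\rho\beta^2|u|^{-2}$.

The integral of $|u|^{-2}$ over $|u|\le B\lambda$ is $C\lambda$. By (V3), the remaining variables contribute $CW^6$. The product is $C\rho\beta^2\lambda W$.

*The set $G_{v,W}$.* The first two integrations are the same. Fix $\theta$, and put $\ell=|y_1\wedge\dot y_1|$. By (V2), the variables $(y_2,\dot y_2)$ contribute $CW^2/(1+\ell)$. We claim that, for fixed $(y_1,\dot y_1)$, the integral over the allowed $u$ satisfies
$$\int\frac{du}{|u|^2}\le\frac{C\lambda^2W^2}{(1+|y_1|)(1+\ell)}. \tag{8}$$

If $|y_1|\le1$, the integral is at most $CW$ and $\ell\le CW$, so (8) holds.

If $|y_1|>1$, condition (7) confines the component $u^\perp$ of $u$ perpendicular to $y_1$ to a disc. Its radius is $a=B\lambda W/(|\theta||y_1|)$, and its centre is at distance $b=\ell/(|\theta||y_1|)$ from the origin. Integrating first along $y_1$,
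$$\int\frac{du}{|u|^2}\le\pi\int_{\rm disc}\frac{du^\perp}{|u^\perp|}\le\frac{Ca^2}{a+b}\le\frac{C\lambda^2W^2}{|y_1|(\lambda W+\ell)} .$$
This proves (8).

Finally, (4) gives
$$\int_{|y_1|,|\dot y_1|\le BW}\frac{dy_1\,d\dot y_1}{(1+|y_1|)(1+\ell)^2}\le CW\log^2W .$$
Therefore
$$|G_{v,W}|\le C\,W^{-5}\cdot\rho\beta^2\cdot W^2\cdot\lambda^2W^2\cdot W\log^2W,$$
as claimed. ∎

## 5. Proof of Theorem A

**Proposition 6.** *There is a constant $B$, depending only on $d$, the masses and $M$, with the following property. Take a solution from $A_M$ with $\inf_{[0,T)}s=0$, and let $0<\kappa<1$. For all large $v$, the solution spends time at least $v^{-3}$ in $E_v$. If $d=3$, it also does at least one of the following:*

*(E) it spends time at least $v^{-3}$ in $E_v^*$;*

*(F) it spends time at least $c\rho/\lambda$ in some $F_{v,W}$;*

*(G) it spends time at least $c\rho/W$ in some $G_{v,W}$.*

*Proof.* We verify the defining inequalities with constants $C$ that do not depend on $B$ or $\kappa$. We then take $B$ larger than all of them.

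**Step 1. The stopping time.** Let $t_v$ be the first time at which $s=v^{-2}$. Since $s$ is positive and continuous on $[0,T)$, we have $t_v\to T$. Lemma 3 with $\sigma=v^{-2}$ gives, for large $v$,
$$w\le Cv\quad\text{on }[0,t_v]. \tag{9}$$

Put $I_v=[t_v-v^{-3},t_v]$. For fixed $t'<T$ and large $v$, Lemma 4 gives
$$R\le C(1+R(t'))+C(T-t')v\quad\text{on }I_v.$$
Choosing $t'$ close enough to $T$, we get $R\le\kappa v/2$ on $I_v$ for large $v$.

Choose two distinct pairs whose distances at time $t_v$ are at most $v^{-2}$, and call them *marked*. By (2), both distances are $O(v^{-2})$ throughout $I_v$.

At any $t\in I_v$, let $x_1$ join the closest pair. At least one marked pair is different from it. Let $x_2$ join the two particles containing the bodies of that marked pair. Then $|x_1|,|x_2|\le Cv^{-2}$. By (3) and (9), we have $z(t)\in E_v$, whichever two blocks are used to define $y_1$. This proves the first assertion.

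Now let $d=3$. To obtain (E), it suffices to find at each $t\in I_v$ two blocks whose relative position $y$ satisfies $|y\wedge\dot y|\le Cv$.

**Step 2. The previous meeting.** The two marked pairs are the edges of a graph on $S$ with three connected components. Call these components **groups**. Their sizes are $(3,1,1)$ or $(2,2,1)$. Call $t\le t_v$ a *meeting time* if two bodies in different groups are at distance at most $1$.

Suppose first that $I_v$ contains a meeting time. Add the meeting pair to the graph, which then has two components. By (2), all three edges have length at most $2$ throughout $I_v$. At each $t\in I_v$, some edge must join two of the three blocks from Step 1. These blocks have diameter $O(v^{-2})$, so their relative position satisfies $|y|\le3$. Thus (E) holds.

Assume from now on that $I_v$ contains no meeting time. Then on $I_v$ the closest pair lies within a group, and the blocks are exactly the groups.

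If there is no meeting time at all, the group centres have bounded accelerations on $[0,t_v]$. Their positions and velocities are then bounded independently of $v$, and (E) holds for large $v$.

Otherwise let $t_0$ be the last meeting time, with bodies $i\in P$ and $j\in P'$ meeting, where $P\neq P'$ are groups. On $[t_0,t_v]$ all distances between different groups are at least $1$. Hence the group centres have accelerations at most $C$ there. We record two consequences.

- **(∗)** If the centres of $P$ and $P'$ are within distance $3$ at time $t_0$, then (E) holds. Indeed, their relative position satisfies $|y(t)-(t-t_0)\dot y(t)|\le C$. So $|y\wedge\dot y|\le C|\dot y|\le Cv$ on $I_v$.
- **(∗∗)** At any time in $[t_0,t_v]$ with $s\le\rho$, the two smallest distances occur within groups. So every group has diameter at most $2\rho$.

If $s(t_0)\le\rho$, these two facts give (E). So assume $s(t_0)>\rho$. Let $t_1$ be the last time in $[t_0,t_v]$ with $s=\rho$. Then $t_1$ precedes $I_v$, and $s\le\rho$ on $[t_1,t_v]$.

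Suppose $w(t_1)\le v^{1/2}$. Lemma 4 with $t'=0$ gives $R(t_1)\le Cv^{1/2}$. At time $t_1$ each group is a union of particles, so its centre has speed at most $v^{1/2}$. The positions and velocities of the group centres are therefore $O(v^{1/2})$ on $[t_1,t_v]$. Again (E) holds.

**Step 3. The incoming motion.** It remains to treat the case $w(t_1)>v^{1/2}$. Let $W$ be the power of $2$ with $W/2<w(t_1)\le W$. By (9), $v^{1/2}\le W\le Cv$.

Let $t_2$ be the first time after $t_1$ with $s=\rho/100$. Let $t_-$ be the smallest time in $[t_0,t_1]$ such that $s\ge\rho/100$ on $[t_-,t_2]$. Thus
$$t_0\le t_-<t_1<t_2<t_v .$$

Apply Lemma 3 on $[t_-,t_2]$ with $\sigma=\rho/100$. Alternative (a) is impossible for large $v$, because $\lambda=o(v^{1/2})$. So the closest pair is fixed on this interval, and
$$\text{each particle's velocity varies by at most }C\lambda\text{ on }[t_-,t_2]. \tag{10}$$
In particular $W/4\le w\le2W$ there. By (1) and Lemma 4,
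$$r\le CW^{-2}=o(\rho),\qquad R\le CW\qquad\text{on }[t_-,t_2]. \tag{11}$$

The closest pair lies within a group. So exactly one group consists of two particles, and the other two groups are single particles. Use the frame in which:

- $x_1$ joins the closest pair;
- $x_2$ joins the two particles that form one group;
- $y_1$ is the centre of $P$ minus the centre of $P'$.

At any time in $[t_-,t_2]$ with $s\le\rho$, fact (∗∗) gives $\bigl||x_2|-s\bigr|\le r$. Hence
$$|x_2(t_1)|\ge\tfrac9{10}\rho,\qquad|x_2(t_2)|\le\tfrac1{50}\rho,\qquad|x_2|\le2\rho\ \text{ on }[t_1,t_2]. \tag{12}$$

Let $J$ be the sum of the angular momenta of the groups about their own centres. In every frame whose blocks are the groups,
$$J=\mu_1\,x_1\wedge\dot x_1+\mu_2\,x_2\wedge\dot x_2 .$$
Step 1 and (3) give $|J(t_v)|\le C/v$.

Forces within a group do not change $J$, and neither does an acceleration common to all members of a group. On $[t_1,t_v]$ the groups have diameter at most $2\rho$ and are at distance at least $1$ from one another. So the accelerations caused by bodies outside a group differ by $O(\rho)$ across that group. Thus $|\dot J|\le C\rho^2$ there. Since $1/v\le\rho^2$, we get $|J|\le C\rho^2$ on $[t_1,t_v]$. By (3) and (11),
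$$|x_2\wedge\dot x_2|\le C(\rho^2+W^{-1})=C\beta\quad\text{on }[t_1,t_2].$$
All the conditions in (6) therefore hold on $[t_1,t_2]$.

**Step 4. The case $t_->t_0$.** Here $s(t_-)=\rho/100$, so $|x_2(t_-)|\le\rho/50$. The vector $x_2$ thus moves out and comes back, which forces it to be slow.

To make this precise, put $u=\dot x_2(t_1)$. By (10), $|\dot x_2-u|\le C_1\lambda$ on $[t_-,t_2]$ for some constant $C_1$. With (12), this gives
$$(t_2-t_-)(|u|+C_1\lambda)\ge\frac\rho2,\qquad(t_2-t_-)(|u|-C_1\lambda)\le\frac\rho{25}.$$
Hence $|u|\le2C_1\lambda$, and $|\dot x_2|\le3C_1\lambda$ on $[t_1,t_2]$. By (12), $t_2-t_1\ge c\rho/\lambda$. This is (F).

**Step 5. The case $t_-=t_0$.** Now (10) holds all the way back to the meeting. Let $h$ be the position of the particle containing $i$ minus that of the particle containing $j$. Then $|h(t_0)|\le2$.

If $P$ and $P'$ are both single particles, then $h=y_1$, and (∗) gives (E).

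Otherwise exactly one of them consists of the two particles joined by $x_2$. Then $h=y_1+\theta x_2$ for some $\theta\in\Theta$. By (10), for $t\in[t_1,t_2]$,
$$|h(t)-(t-t_0)\dot h(t)|\le C\lambda .$$
Since $|x_2|\le2\rho$, we also have $|y_1-(t-t_0)\dot h|\le C\lambda$. Taking the wedge product with $\dot h$ gives
$$|y_1\wedge(\dot y_1+\theta\dot x_2)|\le C\lambda W ,$$
which is (7). Finally, (12) and $|\dot x_2|\le CW$ give $t_2-t_1\ge c\rho/W$. This is (G). ∎

*Proof of Theorem A.* Split $A_M$ into the set $A'$ where $\inf s=0$ and the set $A''$ where $\inf s>0$.

**The set $A'$.** Fix $\kappa$, and let $v\to\infty$ through the integers.

For $d\ge4$, Lemmas 1 and 5 show that the initial conditions spending time $v^{-3}$ in $E_v$ have measure at most $Cv^{7-2d}$, which tends to $0$. Every point of $A'$ has this property for all large $v$. By Fatou's lemma, $A'$ is null.

For $d=3$, the same lemmas show that the initial conditions satisfying (E) have measure at most $C\kappa^2$. For a given $W$, those satisfying (F) or (G) have measure at most
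$$C\left(\frac\lambda\rho|F_{v,W}|+\frac W\rho|G_{v,W}|\right)\le C\beta^2\lambda^2W\log^2W .$$
Sum over the powers of $2$ in $[v^{1/2},Bv]$, using $\beta^2\le2\rho^4+2W^{-2}$. The sum is at most
$$C\lambda^2\bigl(\rho^4v+v^{-1/2}\bigr)\log^2v=C\bigl(v^{-1/5}+v^{-1/10}\bigr)\log^2v ,$$
which tends to $0$. Proposition 6 and Fatou's lemma give $|A'|\le C\kappa^2$. The constant does not depend on $\kappa$, so $A'$ is null.

**The set $A''$.** For a solution from $A''$, Lemmas 3 and 4 show that $w$ and $R$ are bounded on $[0,T)$. It suffices to treat the subset where both are at most a given integer $k$.

We have $\inf r=0$, since otherwise all accelerations would be bounded and the solution would extend past $T$. For every small $\varepsilon$ there is therefore an interval on which $r$ passes from $2\varepsilon$ to $\varepsilon$ while staying between these values. By (1), this interval has length at least $c\varepsilon^{3/2}$.

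By (V1) and (3), during this interval the state lies in a set of volume at most $C_k\varepsilon^{(d+2)/2}$, independent of the solution. Lemma 1 bounds the measure of the corresponding initial conditions by $C_k\varepsilon^{(d-1)/2}$. Let $\varepsilon\to0$ and apply Fatou's lemma again.

Thus every $A_M$ is null, which proves the theorem. ∎

## 6. Proof of Theorem B

The *displacement energy* $e(\mathcal K)$ of a compact set $\mathcal K\subset\mathbb R^{2n}$ is the infimum of
$$\int_0^1(\max h_t-\min h_t)\,dt$$
over smooth compactly supported Hamiltonians $h_t$ whose time-one map takes $\mathcal K$ to a set disjoint from $\mathcal K$. It is invariant under symplectic diffeomorphisms of $\mathbb R^{2n}$. We use Hofer's theorem that *every ball has positive displacement energy* ([H]; see also [HZ, Chapter 5]).

Now all $N$ bodies are included, in the original inertial coordinates. Put $n=dN$, $Q=(\sqrt{m_i}\,q_i)_{i\le N}$ and $P=\dot Q$. These are symplectic coordinates. Suppose $T\le\tau$ on $\mathcal K$.

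For $0<\varepsilon\le1$, put
$$U_\varepsilon=\sum_{i<j}\frac{m_im_j}{\sqrt{|q_i-q_j|^2+\varepsilon^2}},\qquad H_\varepsilon=\tfrac12|P|^2-U_\varepsilon .$$
The forces are smooth and bounded, so the flow $\varphi_\varepsilon^t$ of $H_\varepsilon$ is defined on all of $\mathbb R^{2n}$ for all time. Choose $b\ge1$, independent of $\varepsilon$, with $|Q|\le b$ and $|H_\varepsilon|\le b$ on $\mathcal K$.

**Step 1. For every $\Lambda\ge b$ there is an $\varepsilon$ such that $U_\varepsilon\ge2\Lambda$ on $\mathcal K'=\varphi_\varepsilon^\tau(\mathcal K)$.**

Since $Q\cdot\nabla U_\varepsilon\ge-U_\varepsilon$, every $\varphi_\varepsilon$-orbit from $\mathcal K$ satisfies
$$\frac{d^2}{dt^2}|Q|^2\ge2|P|^2-2U_\varepsilon\ge-2b .$$
So $Z(t)=|Q(t)|^2+bt^2$ is convex.

Let $D>b^2+b\tau^2$. By von Zeipel's theorem, every Newtonian orbit from $\mathcal K$ has $|Q|^2>D$ at some time before its singular time. By continuous dependence and compactness of $\mathcal K$, there is an $\varepsilon$ such that every $\varphi_\varepsilon$-orbit from $\mathcal K$ has $|Q|^2>D$ at some time in $[0,\tau]$.

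As $Z(0)\le b^2$, convexity gives $Z(\tau)>D$ and $\dot Z(\tau)\ge(Z(\tau)-b^2)/\tau$. At time $\tau$ we therefore have
$$|Q|^2\ge D-b\tau^2,\qquad2|Q||P|+2b\tau\ge\frac{|Q|^2-b^2}{\tau}.$$
So $|P|$ is uniformly large on $\mathcal K'$ when $D$ is large. Since $U_\varepsilon\ge\frac12|P|^2-b$, the claim follows.

**Step 2. We have $e(\mathcal K')\le C\Lambda^{-1/2}$, with $C$ depending only on $d$ and the masses.**

On $\mathcal K'$ we have $|P|\le2\sqrt{U_\varepsilon}$. Fix a unit vector $a\in\mathbb R^n$ that represents a collision-free configuration. Take a smooth function $0\le\psi\le1$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. Define
$$g=5\,\psi(U_\varepsilon/\Lambda)\sqrt{U_\varepsilon},\qquad f(Q)=\int_{-\infty}^0g(Q+\xi a)\,d\xi .$$
Since $U_\varepsilon\le C/\min_{i<j}|q_i-q_j|$,
$$0\le g\le C\sum_{i<j}|q_i-q_j|^{-1/2}\,\mathbf 1_{\{|q_i-q_j|\le C/\Lambda\}} .$$

Along the line $Q+\xi a$, each difference $q_i-q_j$ moves with a fixed nonzero velocity. So $|q_i-q_j|\ge c|\xi-\xi_{ij}|$ for some number $\xi_{ij}$ that depends continuously on $Q$. It follows that $f$ is smooth and $0\le f\le C\Lambda^{-1/2}$.

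The time-one map of the Hamiltonian $f$ is $(Q,P)\mapsto(Q,P-\nabla f(Q))$. For $(Q,P)\in\mathcal K'$,
$$|\nabla f|\ge a\cdot\nabla f=g=5\sqrt{U_\varepsilon}.$$
Hence $|P-\nabla f|\ge3\sqrt{U_\varepsilon}$, and the image point is not in $\mathcal K'$.

Multiply $f$ by a compactly supported cutoff with values in $[0,1]$ that equals $1$ near the trajectories of $\mathcal K'$ for $0\le t\le1$. The resulting Hamiltonian still displaces $\mathcal K'$, which proves Step 2.

**Conclusion.** By symplectic invariance, $e(\mathcal K)=e(\mathcal K')\le C\Lambda^{-1/2}$ for every $\Lambda\ge b$. So $e(\mathcal K)=0$.

Suppose a nonempty open set consisted of initial conditions leading to noncollision singularities. The sets $\{T\le k\}$, $k\in\mathbb N$, are relatively closed and cover it. By Baire's theorem, it contains a closed ball on which $T$ is bounded. This ball would have displacement energy zero, contradicting Hofer's theorem. ∎
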